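\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\Kalg}{K^{\operatorname{alg}}}
\newcommand{\Ldiv}{\mathcal{L}_{\operatorname{div}}}
\newcommand{\defn}[1]{{\bf #1}}

\title[Dimension-free incidence bounds]{Dimension-free incidence bounds in positive characteristic via valuations and Hilbert functions}
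\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound incidences for $K_{d,s}$-free algebraic relations over valued fields with finite residue field, with exponents depending only on $d$ and $s$. In particular, over function fields over finite fields, $K_{2,2}$-free algebraic relations of any dimension satisfy the Szemer\'edi--Trotter bound. Freeness is assumed over the algebraic closure, or over some perfect henselian extension. We show that freeness of the finite graph alone is not enough.
\end{abstract}

\maketitle

\section{Introduction}

Our main result is an incidence bound whose exponents do not depend on the dimension.

\begin{theorem}\label{t:main}
Let $K$ be a field admitting a valuation with finite residue field, for instance a finitely generated extension of $\F_p$. Let $E\subseteq(\Kalg)^n\times(\Kalg)^m$ be a boolean combination of zero sets of polynomials over $K$. Let $d,s\ge2$, and suppose that $E$ is $K_{d,s}$-free, meaning that it contains no product $A_0\times B_0$ with $|A_0|=d$ and $|B_0|=s$.

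Then there is $C>0$ such that all finite $A\subseteq K^n$ and $B\subseteq K^m$ satisfy
\begin{equation}\label{e:main}
|E\cap(A\times B)|\le C\Bigl(|A|^{\frac{d(s-1)}{ds-1}}|B|^{\frac{s(d-1)}{ds-1}}+|A|+|B|\Bigr).
\end{equation}
If $n,m\ge2$, then $d$ and $s$ may be replaced in the exponents by $\min(d,m)$ and $\min(s,n)$.
\end{theorem}

For $d=s$ and $|A|=|B|=N$ the bound is $O(N^{2-\frac2{s+1}})$. For $d=s=2$ it is the Szemer\'edi--Trotter bound, which is best possible over $\F_p(t)$.

\subsection{Background and motivation}
Bays and Martin used distality to prove the following \cite[Theorems~1.1 and~6.1]{BM}.

\begin{fact}\label{f:BM}
Suppose $K$ is a valued field with finite residue field, and $E\subseteq K^n\times K^m$ is $K_{d,s}$-free and quantifier-free definable in the language of valued fields. Then for some $\epsilon>0$, finite sets $A\subseteq K^n$ and $B\subseteq K^m$ satisfy
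\[|E\cap(A\times B)|=O\bigl(|A|^{1-\epsilon}|B|^{\frac{d-1}d(1+\epsilon)}+|A|+|B|\bigr).\]
\end{fact}

Their $\epsilon$ depends on the residue field and on the complexity of $E$. Tartarotti \cite{Tar} removed the dependence on the residue field, and obtained the main term $|A|^{8/9}|B|^{5/9}$ for points and lines. In general her $\epsilon$ still depends on the dimensions and on the degrees of the defining polynomials. The bound \eqref{e:main} implies the conclusion of Fact~\ref{f:BM} with
\[\epsilon=\frac1{ds-1}.\]

Over arbitrary fields, Lewko \cite{Lew} proved the Szemer\'edi--Trotter bound with an extra term $|A||B|/p$ in characteristic $p$; see also Miao and Xie \cite{MX}. Le Quang-Ham \cite{LQH} extended this to algebraic relations with $n=m=2$. For fixed $p$, the extra term leaves no power saving. The bound of Milojevi\'c, Sudakov and Tomon \cite{MST} holds in every characteristic, and is $O(N^{2-1/n})$ when $n=m$ and $|A|=|B|=N$.

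Even in characteristic $0$, the general bounds deteriorate with the dimension. The semialgebraic bound of Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ}, as sharpened by Tidor and Yu \cite{TY}, is $O(N^{2-\frac2{n+1}})$ when $n=m$. The exponents in \eqref{e:main} are instead those of Pach and Sharir \cite{PS} for curves in the real plane. The closest dimension-free result we know is that of Solymosi and Tao \cite{ST}. It gives the case $d=s=2$, with an arbitrarily small loss in the exponent, for real varieties meeting transversally. Their hypotheses and ours are incomparable.

Theorem~\ref{t:main} asks for freeness over $\Kalg$, whereas Fact~\ref{f:BM} asks for it only over $K$. In Theorem~\ref{t:valued} we replace $\Kalg$ by any perfect henselian extension of $K$, and allow the same relations as in Fact~\ref{f:BM}. So for fields such as $\Q_p$ or the perfect hull of $\F_q((t))$, we obtain \eqref{e:main} under exactly the hypotheses of Fact~\ref{f:BM}. We do not know whether freeness over $K$ suffices for $K=\F_p(t)$. Some assumption on points outside $A\times B$ is necessary, however: Proposition~\ref{p:norm} gives $K_{2,2}$-free finite algebraic graphs over $\F_p(t)$ with $N^{3/2-\delta}$ edges, for any $\delta>0$.

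The proof compares the Hilbert functions of $A$ and $B$. If $B$ imposes many independent conditions on polynomials of degree $D$, then the neighbourhood of a typical $b\in B$ imposes far fewer conditions than $A$ does (Section~\ref{s:det}). The valuation turns this into a partition of $A$ in which a typical neighbourhood meets few cells (Section~\ref{s:part}). The same holds with $A$ and $B$ exchanged. We increase $D$ until one side imposes many conditions, and then partition the other side (Section~\ref{s:inc}).

The partition plays the role of the polynomial partition of Guth and Katz \cite{GK}. Lemma~\ref{l:lattice} is a form of semistable reduction, analogous to the isotropic position of Barthe \cite{Bar} and Forster \cite{For}. We count cells by the linear independence method of R\'onyai, Babai and Ganapathy \cite{RBG}, and we apply the bound inductively inside cells as in \cite{ST}.

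\section{Preliminaries}

\begin{notation}
Given $G\subseteq K^n\times K^m$, we write $I(A,B):=|G\cap(A\times B)|$. The elements of $G(b):=\{a:(a,b)\in G\}$ are the \defn{neighbours} of $b$.

We write $X\lesssim Y$ or $X=O(Y)$ for $X\le CY$. Here $C$ may depend on the relation, on $n,m,d,s$, and on the size of the residue field, but on nothing else.
\end{notation}

For finite $S\subseteq K^n$ and real $D\ge0$, let $H_S(D)$ be the dimension of the space of functions on $S$ given by polynomials of degree at most $D$. This is the rank of the family of evaluation functionals at the points of $S$. So it is monotone and subadditive in $S$, and is unchanged by extending $K$.

We call $S$ \defn{$D$-independent} if $H_S(D)=|S|$. Equivalently, the indicator function on $S$ of each point is given by a polynomial of degree at most $D$. Any set of $c$ points is $(c-1)$-independent.

\begin{lemma}\label{l:doubling}
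For any integer $\lambda\ge1$, we have $H_S(\lambda D)\le\lambda^nH_S(D)$.
\end{lemma}
\begin{proof}
Fix a monomial order refining the degree. Call $\gamma\in\N^n$ standard if $x^\gamma$ is not the leading monomial of a polynomial vanishing on $S$. Then $H_S(D)$ counts the standard $\gamma$ with $|\gamma|\le D$. The standard exponents are closed downwards, and the coordinatewise map $\gamma\mapsto\lfloor\gamma/\lambda\rfloor$ is at most $\lambda^n$-to-one.
\end{proof}

\begin{fact}[{\cite{Edm}}]\label{f:Edmonds}
Let $T\ge1$ be an integer. A finite family of vectors is a union of $T$ linearly independent subfamilies if and only if each subfamily has size at most $T$ times its rank.
\end{fact}

Finitely generated fields admit valuations with finite residue field \cite[Lemma~4.1]{BM}. We also use the standard fact that any valued field has an extension with the same residue field and non-trivial divisible value group. To obtain one, adjoin a transcendental with a new value \cite[Corollary~2.2.3]{EP}. Then repeatedly adjoin an $\ell$-th root of an element whose value is not divisible by the prime $\ell$; each such step is totally ramified.

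\section{Determined relations}\label{s:det}

\subsection{Freeness and algebraicity}
We use freeness only through the following property.

\begin{definition}
Let $\cP$ be a finite set of polynomials $P(x_1,\dots,x_d,Y)$ over an extension of $K$, where each $x_i$ is an $n$-tuple of variables and $Y$ is a single variable. A tuple $\bar a\in(K^n)^d$ \defn{determines} $b\in K^m$ via $\cP$ if each coordinate of $b$ is a root of a non-zero polynomial $P(\bar a,Y)$ with $P\in\cP$.

A relation $G\subseteq K^n\times K^m$ is \defn{$d$-determined} if there are $\cP$ and $c\ge d$ such that any $c$ distinct neighbours of any $b$ include distinct $a_1,\dots,a_d$ which determine $b$ via $\cP$. Fixing $\cP$ and $c$, we call such a tuple $(a_1,\dots,a_d,b)$ a \defn{star}, with \defn{centre} $b$ and \defn{leaves} $a_i$.
\end{definition}

Suppose $G$ is $d$-determined and $N\subseteq G(b)$ is finite with $|N|\ge c$. Averaging over the $c$-element subsets of $N$ gives
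\begin{equation}\label{e:stars}
|N|^d\lesssim|\{\text{stars with centre $b$ and leaves in $N$}\}|.
\end{equation}
Each tuple $\bar a$ determines $O(1)$ points $b$, so we obtain the K\H{o}v\'ari--S\'os--Tur\'an type bound
\begin{equation}\label{e:KST}
I(A,B)\lesssim|A|^d+|B|.
\end{equation}

Let $\Ldiv$ be the ring language with a symbol for $\val(x)\le\val(y)$.

\begin{lemma}\label{l:hensel}
Let $L$ be a perfect henselian non-trivially valued field. Suppose $E\subseteq L^n\times L^m$ is quantifier-free definable in $\Ldiv(L)$ and $K_{d,s}$-free for some $s$. Then $E$ is both $d$-determined and $m$-determined.
\end{lemma}
\begin{proof}
Let $e\in\{d,m\}$, and suppose $E$ is not $e$-determined. By compactness, in some elementary extension $L^*$ there is a point $b$ with distinct neighbours $a_1,a_2,\dots$ such that $b$ is not algebraic over $L_J:=L(a_j:j\in J)$ whenever $|J|\le e$.

We first find a finite set $J$ such that $\delta:=\trd(b/L_J)>0$, and $\trd(b/L_{J\cup\{j\}})=\delta$ for at least $d$ indices $j$. If $e=d$, take $J=\{1,\dots,d\}$ and $j\in J$. If $e=m$, take $J$ of maximal size subject to $\trd(b/L_J)\le m-|J|$. Then $|J|\le m$, so $\delta>0$. By maximality, every $j\notin J$ satisfies $\trd(b/L_{J\cup\{j\}})\ge m-|J|\ge\delta$.

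Let $F$ be the relative algebraic closure of $L_J$ in $L^*$, and let $V$ be the locus of $b$ over $F$. Since $L^*$ is perfect, $F(b)/F$ is regular. So $V$ is geometrically integral of dimension $\delta$, and $b$ is a smooth point of $V$.

For each of our $d$ indices $j$, the point $b$ is generic in $V$ over $F(a_j)$. Hence a polynomial over $F(a_j)$ which vanishes at $b$ vanishes on $V$. A polynomial which does not vanish at $b$ has constant valuation near $b$. So all points of $V(L^*)$ sufficiently close to $b$ are related to all $d$ of these $a_j$. There are infinitely many such points, by the implicit function theorem for henselian fields. This contradicts $K_{d,s}$-freeness, which passes to $L^*$.
\end{proof}

\subsection{Hilbert functions of neighbourhoods}
In this subsection $G\subseteq K^n\times K^m$ is $d$-determined, $S\subseteq K^n$ is finite, and $D\ge1$ is an integer.

\begin{lemma}\label{l:stars}
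If $\Sigma\subseteq K^{dn+m}$ is a finite set of stars with leaves in $S$, then $H_\Sigma(D)\lesssim H_S(D)^d$.
\end{lemma}
\begin{proof}
Write $(\bar x,y)$ for the coordinates on $K^{dn+m}$. We split $\Sigma$ into $O(1)$ parts, according to which member of $\cP$ is used for each coordinate of the centre and to its degree after specialisation. So by subadditivity we may assume that for each $j\le m$ there is a polynomial
\[Q_j(\bar x,Y)=q_j(\bar x)Y^{\nu_j}+(\text{terms of lower degree in $Y$}),\]
a truncation of a member of $\cP$, such that $q_j(\bar x)$ vanishes nowhere on $\Sigma$ and $Q_j(\bar x,y_j)$ vanishes on $\Sigma$.

For $l\le D$, division by $Q_j$ shows that $q_j^Dy_j^l$ agrees on $\Sigma$ with a polynomial of degree less than $\nu_j$ in $y_j$ and of degree $O(D)$ in $\bar x$. Hence multiplication by $(q_1\cdots q_m)^D$ embeds the space of polynomial functions of degree at most $D$ on $\Sigma$ into
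\[\sum_{\gamma_1<\nu_1,\dots,\gamma_m<\nu_m}y^\gamma U,\]
where $U$ is the space of functions on $\Sigma$ given by polynomials in $\bar x$ of degree at most $\lambda D$, for some integer $\lambda=O(1)$. Finally, $\dim U\le H_S(\lambda D)^d\lesssim H_S(D)^d$ by Lemma~\ref{l:doubling}.
\end{proof}

\begin{lemma}\label{l:nbhd}
Let $\rho\ge1$, and let $B\subseteq K^m$ be a finite disjoint union of $D$-independent sets, each of size at least $\rho^d$. Then
\[\sum_{b\in B,\ |G(b)\cap S|\ge c}H_{G(b)\cap S}(D)\lesssim\frac{|B|}\rho H_S(D).\]
\end{lemma}
\begin{proof}
We may assume that $B$ is itself $D$-independent and $|B|\ge\rho^d$. For each $b$ in the sum, choose a maximal $cD$-independent set $S_b\subseteq G(b)\cap S$. Then $|S_b|\ge c$ and $|S_b|\ge H_{G(b)\cap S}(D)$.

Let $\Sigma$ be the set of stars whose centre is such a $b$ and whose leaves lie in $S_b$. Given $(\bar a,b)\in\Sigma$, multiply an indicator polynomial for $b$ in $B$ by indicator polynomials for the $a_i$ in $S_b$. The product is the indicator function of $(\bar a,b)$ in $\Sigma$. So $\Sigma$ is $(cd+1)D$-independent. By \eqref{e:stars} and Lemmas~\ref{l:stars} and~\ref{l:doubling},
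\[\sum_b|S_b|^d\lesssim|\Sigma|=H_\Sigma((cd+1)D)\lesssim H_S(D)^d.\]
H\"older's inequality now gives $\sum_b|S_b|\lesssim|B|^{1-1/d}H_S(D)\le|B|H_S(D)/\rho$.
\end{proof}

\section{Partitions over valued fields with finite residue field}\label{s:part}

Throughout this section $K$ is a valued field with valuation ring $\cO$ and residue field $\F_q$. Since Hilbert functions are unchanged by field extension, we may assume that the value group $\Gamma$ is non-trivial and divisible.

\subsection{Balanced lattices}

\begin{lemma}\label{l:lattice}
Let $(z_a)_{a\in A}$ be a finite family of non-zero vectors in $K^M$ which is a union of $T$ linearly independent subfamilies. After rescaling each $z_a$ and changing the basis of $K^M$, all $z_a$ lie in $\cO^M$ and have non-zero reduction $\bar z_a\in\F_q^M$, and no line through $0$ contains $\bar z_a$ for more than $T$ indices $a$.
\end{lemma}
\begin{proof}
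By adding vectors, we may assume that the family is a disjoint union of bases $S_1,\dots,S_T$. For $w\in\Gamma^A$, put
\[\mu(w):=\min_S\Bigl(\val(\det S)+\sum_{a\in S}w_a\Bigr),\qquad\Phi(w):=T\mu(w)-\sum_{a\in A}w_a,\]
where $S$ ranges over the subfamilies which are bases. Then $\Phi$ is bounded above by $\sum_j\val(\det S_j)$. It is a minimum of finitely many affine functions with integer slopes, so it attains a maximum, by Fourier--Motzkin elimination in the divisible group $\Gamma$.

Rescale the $z_a$ so that the maximum is attained at $w=0$. Change basis so that a basis attaining $\mu(0)$ is the standard one. Now $\Phi\le0$ and all $\val(\det S)\ge0$, so all $z_a\in\cO^M$ by Cramer's rule.

Choose $\gamma>0$ in $\Gamma$ such that $M\gamma$ is less than every positive value $\val(\det S)$. For $J\subseteq A$, let $w^J$ be $-\gamma$ on $J$ and $0$ elsewhere. Then
\[T\mu(w^J)+|J|\gamma=\Phi(w^J)\le0.\]
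Suppose $\bar z_a=0$. Every basis containing $z_a$ then has determinant of positive value, so $\mu(w^{\{a\}})\ge0$, which contradicts this inequality.

Suppose instead that the $\bar z_a$ with $a\in J$ lie on a line through $0$. Every basis containing two of these $z_a$ has determinant of positive value. So $\mu(w^J)\ge-\gamma$, and hence $|J|\le T$.
\end{proof}

\subsection{Random cells}

\begin{lemma}\label{l:cells}
Let $D\ge1$, and let $A\subseteq K^n$ be a union of $T$ finite $D$-independent sets. There is a random partition of $A$ into cells such that:
\begin{enumerate}[(i)]
\item for each $a\in A$, the cell containing $a$ has expected size at most $2T$;
\item in every outcome, each $N\subseteq A$ meets at most $(2(n+1)q)^nH_N(D)$ cells.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $D_j:=D/2^j$, and let $J$ be least with $D_J<1$. By Lemma~\ref{l:doubling}, every $S\subseteq A$ satisfies
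\[|S|\le TH_S(D)\le2^{jn}TH_S(D_j).\]
So by Fact~\ref{f:Edmonds}, $A$ is a union of $2^{jn}T$ sets which are $D_j$-independent.

For $0\le j\le J$, apply Lemma~\ref{l:lattice} to the evaluation functionals on polynomials of degree at most $D_j$. We obtain a basis $(e_{j,i})_{i\le M_j}$ of these polynomials and scalars $c_j(a)\in K^\times$ such that the vector $(c_j(a)e_{j,i}(a))_i$ lies in $\cO^{M_j}$ and has non-zero reduction $\bar z_j(a)$. Each line through $0$ contains $\bar z_j(a)$ for at most $2^{jn}T$ points $a$.

Let $k:=(n+1)q$. For each $j<J$, choose $k$ uniformly random linear forms on $\F_q^{M_j}$, making all choices independently. Lift each form to an $\cO$-linear combination $f$ of the $e_{j,i}$, and call $f$ a \emph{test of level $j$}. Say that $a$ \emph{passes} $f$ if the form is non-zero at $\bar z_j(a)$, that is, if $c_j(a)f(a)$ is a unit. Two points lie in the same cell if they pass the same tests.

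(i) Suppose $\bar z_j(a)$ and $\bar z_j(a')$ are not proportional. Then a test of level $j$ separates $a$ from $a'$ with probability $2(q-1)/q^2\ge1/q$. So all $k$ tests of level $j$ fail to separate them with probability at most $2^{-(n+1)}$.

Fix $a$. For $a'\in A$, let $j(a')$ be the least $j$ for which $\bar z_j(a)$ and $\bar z_j(a')$ are proportional; this exists because $M_J=1$. At most $2^{jn}T$ points have $j(a')=j$, and each of them shares a cell with $a$ with probability at most $2^{-(n+1)j}$. Summing over $j$ gives (i).

(ii) Choose a point $a_\sigma\in N$ in each cell $\sigma$ meeting $N$. For a test $f$ of level $j$, put $f_\sigma:=f$ if $a_\sigma$ passes $f$. Otherwise, let $f_\sigma$ be some $e_{j,i}$ such that $c_j(a_\sigma)e_{j,i}(a_\sigma)$ is a unit. Set
\[F_\sigma:=\prod_ff_\sigma,\qquad\chi(a):=\prod_{j<J}c_j(a)^k.\]
The matrix $(\chi(a_\tau)F_\sigma(a_\tau))_{\sigma,\tau}$ has entries in $\cO$, with units on the diagonal. If its $(\sigma,\tau)$ entry is a unit, then $a_\tau$ passes every test which $a_\sigma$ passes. Order the cells compatibly with inclusion of the sets of tests passed. The reduction of the matrix is then triangular with non-zero diagonal.

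So the $F_\sigma$ are linearly independent on $N$. Their degrees are at most $k\sum_jD_j\le2kD$, and (ii) follows from Lemma~\ref{l:doubling}.
\end{proof}

\subsection{Concluding the partition}

\begin{proposition}\label{p:cutting}
Let $G\subseteq K^n\times K^m$ be $d$-determined, and let $D$, $\rho$ and $B$ be as in Lemma~\ref{l:nbhd}. Let $A\subseteq K^n$ be finite and non-empty, and let $r\ge H_A(D)$. Then there is a family of disjoint sets $\sigma\subseteq A$, with associated sets $B_\sigma\subseteq B$, such that
\[|\sigma|\le1+\frac{|A|}r,\qquad\sum_\sigma|B_\sigma|\lesssim\frac{r|B|}\rho,\]
and
\[I(A,B)\le2\sum_\sigma I(\sigma,B_\sigma)+O(|B|\log(2r)).\]
\end{proposition}
\begin{proof}
Exhaust $A$ by repeatedly removing a maximal $D$-independent subset of what remains. The sizes of the removed sets are non-increasing and at most $r$. For $0\le i\le\log_2r$, let $A_i$ be the union of those with size in $[2^i,2^{i+1})$, and let $T_i$ be their number. We ignore empty $A_i$.

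Put $h_i:=H_{A_i}(D)$. Then $h_i<2^{i+1}$, by maximality of the first of the sets making up $A_i$. Hence
\begin{equation}\label{e:classes}
\sum_ih_i\le4r,\qquad\sum_iT_ih_i\le2|A|.
\end{equation}

Let $N_{i,b}:=G(b)\cap A_i$ if this set has at least $c$ elements, and let $N_{i,b}:=\emptyset$ otherwise. Give $a\in A_i$ the weight $|\{b\in B:a\in N_{i,b}\}|$. The total weight is at least $I(A,B)-c|B|(1+\log_2r)$.

Apply Lemma~\ref{l:cells} to $A_i$. By Markov's inequality, each point lies in a cell of size at most $4T_i$ with probability at least $1/2$. So in some outcome such cells carry at least half the weight of $A_i$. Discard the other cells. Put $T:=\lceil|A|/r\rceil$, and cut each remaining cell into at most $1+4T_i/T$ pieces of size at most $T$. These pieces are the sets $\sigma$.

For $\sigma\subseteq A_i$, let $B_\sigma:=\{b\in B:N_{i,b}\cap\sigma\ne\emptyset\}$. The weight of $\sigma$ is at most $I(\sigma,B_\sigma)$, which gives the bound on $I(A,B)$. By Lemma~\ref{l:cells}(ii), Lemma~\ref{l:nbhd} and \eqref{e:classes},
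\[\sum_\sigma|B_\sigma|\lesssim\sum_i\Bigl(1+\frac{4T_i}T\Bigr)\sum_{b\in B}H_{N_{i,b}}(D)\lesssim\frac{|B|}\rho\sum_i\Bigl(1+\frac{4T_i}T\Bigr)h_i\le\frac{12r|B|}\rho.\qedhere\]
\end{proof}

\section{Incidence bounds}\label{s:inc}

\begin{theorem}\label{t:det}
Let $K$ be a valued field with finite residue field, and let $d,s\ge2$. Suppose $G\subseteq K^n\times K^m$ is $d$-determined and its transpose is $s$-determined. Put
\[\alpha:=\frac{d(s-1)}{ds-1},\qquad\beta:=\frac{s(d-1)}{ds-1}.\]
Then $I(A,B)\lesssim|A|^\alpha|B|^\beta+|A|+|B|$ for all finite $A\subseteq K^n$ and $B\subseteq K^m$.
\end{theorem}
\begin{proof}
Note that $\alpha,\beta\in(\frac12,1)$ and $\alpha+\beta-1=\beta(s-1)/s$.

Fix finite non-empty sets $A_0\subseteq K^n$ and $B_0\subseteq K^m$. Choose non-empty $A\subseteq A_0$ and $B\subseteq B_0$ maximising
\[\Theta:=\frac{I(A,B)}{|A|^\alpha|B|^\beta+|A|+|B|}.\]
It suffices to bound $\Theta$ independently of $A_0$ and $B_0$. By maximality, the required inequality holds with constant $\Theta$ for all subsets of $A$ and $B$.

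Define $u,v>0$ by $|A|=u^sv$ and $|B|=uv^d$. Then
\[M:=|A|^\alpha|B|^\beta=u^sv^d=|A|v^{d-1}=|B|u^{s-1}.\]
The statement is invariant under transposing $G$ and exchanging $d$ with $s$, so we may assume $v\le u$.

Fix $\eta\in(0,1)$ with $\eta^{\alpha+\beta-1}\le1/8$. Let $\Lambda\ge1$ and $v_0\ge16$ be constants to be chosen at the end; implied constants will not depend on them. By \eqref{e:KST} for the transpose,
\[I(A,B)\lesssim|B|^s+|A|=|A|(v^{ds-1}+1).\]
This bounds $\Theta$ if $v\le v_0$. So assume $v>v_0$. In particular, $|A|,|B|\le M/v_0$.

\begin{claim*}
Let $A'\subseteq A$ and $B'\subseteq B$. If $|A'|\ge(1-\eta)|A|$ and $|B'|\ge\eta|B|$, then $I(A',B')\ge\eta\Theta M/4$. The same conclusion holds if $|A'|\ge\eta|A|$ and $|B'|\ge(1-\eta)|B|$.
\end{claim*}
\begin{proof}[Proof of Claim]
The two statements have the same proof, so we treat the first. Let $y:=|B'|/|B|\ge\eta$. Applying maximality to $(A,B\setminus B')$ gives
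\[I(A,B')\ge\Theta M\bigl(1-(1-y)^\beta\bigr)\ge\Theta My/2.\]
Applying it to $(A\setminus A',B')$ gives
\[I(A\setminus A',B')\le\Theta\bigl(\eta^\alpha y^\beta M+\eta|A|+y|B|\bigr)\le\Theta My\bigl(\eta^{\alpha+\beta-1}+2/v_0\bigr)\le\Theta My/4.\]
Subtracting proves the claim.
\end{proof}

Call an integer $D\ge1$ \emph{good for $A$} if some $A^+\subseteq A$ with $|A^+|\ge\eta|A|$ is a disjoint union of $D$-independent sets of size at least $v^s$. Call it \emph{good for $B$} if some $B^+\subseteq B$ with $|B^+|\ge\eta|B|$ is a disjoint union of $D$-independent sets of size at least $(\Lambda v)^d$. Since $|A|\ge v^s$, every large $D$ is good for $A$. Let $D$ be the least integer which is good for $A$ or for $B$.

There are $A^-\subseteq A$ and $B^-\subseteq B$ with $|A^-|\ge(1-\eta)|A|$ and $|B^-|\ge(1-\eta)|B|$ such that
\[H_{A^-}(D)\le C_1v^s,\qquad H_{B^-}(D)\le C_1(\Lambda v)^d,\]
where $C_1:=2^{n+m}$. Indeed, if $D=1$ we take $A^-=A$ and $B^-=B$. Otherwise, remove $(D-1)$-independent sets of size at least $v^s$ from $A$ for as long as possible. Since $D-1$ is not good for $A$, fewer than $\eta|A|$ points are removed. The remainder $A^-$ has $H_{A^-}(D-1)<v^s$, and Lemma~\ref{l:doubling} applies because $D\le2(D-1)$. We obtain $B^-$ in the same way.

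\smallskip
\emph{Case 1: $D$ is good for $A$.}
Apply Proposition~\ref{p:cutting} to the transpose of $G$ and the sets $B^-$ and $A^+$, with $\rho=v$ and $r=C_1(\Lambda v)^d$. We obtain disjoint sets $\tau\subseteq B^-$ and sets $A_\tau\subseteq A^+$ with
\[|\tau|\le2u,\qquad\sum_\tau|A_\tau|\lesssim\Lambda^dv^{d-1}|A|=\Lambda^dM.\]
The error term satisfies $|A|\log(2r)\lesssim\Lambda v|A|\le\Lambda M$. By the Claim and \eqref{e:KST} for the transpose,
\[\Theta M\lesssim I(A^+,B^-)\lesssim\sum_\tau\bigl(|\tau|^s+|A_\tau|\bigr)+\Lambda M\lesssim u^{s-1}|B|+\Lambda^dM.\]
So $\Theta\lesssim\Lambda^d$.

\smallskip
\emph{Case 2: $D$ is good for $B$.}
Apply Proposition~\ref{p:cutting} to $G$ and the sets $A^-$ and $B^+$, with $\rho=\Lambda v$ and $r=C_1v^s$. We obtain disjoint sets $\sigma\subseteq A^-$ and sets $B_\sigma\subseteq B^+$ with
\[|\sigma|\le\frac{2|A|}{v^s},\qquad\sum_\sigma|B_\sigma|\lesssim\frac{v^{s-1}|B|}\Lambda\le\frac M\Lambda.\]
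The error term satisfies $|B|\log(2r)\lesssim v|B|\le M$. By H\"older's inequality,
\begin{align*}
\sum_\sigma|\sigma|^\alpha|B_\sigma|^\beta
&\le\bigl(\max_\sigma|\sigma|\bigr)^{\alpha+\beta-1}\Bigl(\sum_\sigma|\sigma|\Bigr)^{1-\beta}\Bigl(\sum_\sigma|B_\sigma|\Bigr)^\beta\\
&\lesssim M\Lambda^{-\beta}v^{\beta(s-1)-s(\alpha+\beta-1)}=M\Lambda^{-\beta}.
\end{align*}
We now use the Claim, and apply maximality to each pair $(\sigma,B_\sigma)$:
\begin{align*}
\Theta M\lesssim I(A^-,B^+)
&\lesssim\Theta\sum_\sigma\bigl(|\sigma|^\alpha|B_\sigma|^\beta+|\sigma|+|B_\sigma|\bigr)+M\\
&\lesssim\Theta M\bigl(\Lambda^{-\beta}+v_0^{-1}\bigr)+M.
\end{align*}
Choose $\Lambda$ and $v_0$ large enough in terms of the implied constant. The first term on the right can then be absorbed into the left side, giving $\Theta\lesssim1$.

With these choices fixed, $\Theta$ is bounded in every case.
\end{proof}

\begin{theorem}\label{t:valued}
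Let $L$ be a perfect henselian non-trivially valued field, and let $K\le L$ be a subfield with finite residue field. Let $E\subseteq L^n\times L^m$ be quantifier-free definable in $\Ldiv(L)$. Let $d,s\ge2$, and suppose that $E$ is $K_{d,s'}$-free and $K_{d',s}$-free for some $d',s'$.

Then there is $C>0$ such that \eqref{e:main} holds for all finite $A\subseteq K^n$ and $B\subseteq K^m$. In the exponents, $d$ may be replaced by $m$ if $m\ge2$, and $s$ may be replaced by $n$ if $n\ge2$.
\end{theorem}
\begin{proof}
By Lemma~\ref{l:hensel}, $E$ is $d$-determined and $m$-determined, and its transpose is $s$-determined and $n$-determined. Apply Theorem~\ref{t:det} to $E\cap(K^n\times K^m)$.
\end{proof}

Theorem~\ref{t:main} is trivial if $K$ is finite. Otherwise the valuation on $K$ is non-trivial. We extend it to $L:=\Kalg$ and apply Theorem~\ref{t:valued}.

\begin{remark}
For $d=s=2$ the bound is attained over $\F_p(t)$ by the usual grid. Take the points of $\F_p[t]_{<i}\times\F_p[t]_{<i+j}$, and the lines with slope in $\F_p[t]_{<j}$ and intercept in $\F_p[t]_{<i+j}$. With $u=p^i$ and $v=p^j$, there are $u^2v$ points, $uv^2$ lines and $u^2v^2$ incidences. We make no claim of optimality for other pairs $(d,s)$.
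\end{remark}

\begin{remark}
Suppose $K$ is an infinite valued field with finite residue field, and $E$ is the zero set of polynomials which have degree at most one in each of the two blocks of variables. Then $K_{d,s}$-freeness over $K$ already gives \eqref{e:main}. Indeed, the common neighbours in $K^m$ of $d$ distinct points of $K^n$ form a finite affine subspace. So there is at most one, and it is given by Cramer's rule. Thus $E(K)$ is $d$-determined, and likewise its transpose is $s$-determined.

For example, points and lines $y=ax+b$ over any finite-dimensional division algebra over $K$ satisfy the Szemer\'edi--Trotter bound.
\end{remark}

\section{The freeness hypothesis}

The bounds of \cite{FPSSZ} and \cite{Tar} require only the finite graph $E\cap(A\times B)$ to be $K_{d,s}$-free. We show that under this hypothesis there is no dimension-free power saving over the elementary bound $O(N^{3/2})$ for $d=s=2$.

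Norm forms were brought to this kind of problem by Koll\'ar, R\'onyai and Szab\'o \cite{KRS}. The idea of lifting a norm form from a finite field was suggested by recent work on Heilbronn's problem \cite{OAI}.

\begin{proposition}\label{p:norm}
Let $K=\F_p(t)$ and $h\ge2$. Put $n:=\binom{3h}h+1$ and $E:=\{(x,y)\in K^n\times K^n:x\cdot y=0\}$. For arbitrarily large $N$, there are $A,B\subseteq K^n$ of size $N$ such that $E\cap(A\times B)$ is $K_{2,2}$-free and has at least $N^{\frac32-\frac1{2h}}$ elements.
\end{proposition}
\begin{proof}
Let $\pi\in\F_p[t]$ be irreducible of degree $k\ge2$. Put $F:=\F_p[t]/(\pi)$ and $Q:=|F|=p^k$. Let $F'/F$ be the extension of degree $h$, and fix a basis of it. The plane $(F')^2$ has $N:=Q^{2h}$ points and $N$ non-vertical lines, with $Q^{3h}$ incidences between them.

For a line $\ell$ given by $y=ax+b$, the norm $\operatorname{N}_{F'/F}(y-ax-b)$ is a polynomial of degree at most $h$ in the $2h$ coordinates over $F$ of the point $P=(x,y)$. It vanishes exactly on $\ell$. Write it as $\phi(P)\cdot\psi(\ell)$, where $\phi(P)\in F^{n-1}$ lists the monomials of degree at most $h$ and $\psi(\ell)\in F^{n-1}$ lists the coefficients. Both $\phi$ and $\psi$ are injective.

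Lift these to vectors $\tilde\phi(P)$ and $\tilde\psi(\ell)$ whose entries are polynomials of degree less than $k$. If $P\in\ell$, then $\tilde\phi(P)\cdot\tilde\psi(\ell)=\pi g$ for some $g\in\F_p[t]$ of degree at most $k-2$. There are fewer than $Q$ such $g$, so some $g$ occurs for at least $Q^{3h-1}$ incident pairs. For this $g$, let
\[A:=\{(\tilde\phi(P),1)\}_P,\qquad B:=\{(\tilde\psi(\ell),-\pi g)\}_\ell.\]
Then $|E\cap(A\times B)|\ge Q^{3h-1}=N^{\frac32-\frac1{2h}}$. Reducing modulo $\pi$ shows that every edge comes from an incidence $P\in\ell$, so the graph is $K_{2,2}$-free.
\end{proof}

Theorem~\ref{t:main} and Proposition~\ref{p:norm} leave one intermediate case open.

\begin{question}
Let $K$ be finitely generated over $\F_p$. Does \eqref{e:main} hold for every algebraic relation whose set of $K$-points is $K_{d,s}$-free? By Proposition~\ref{p:norm}, a proof would have to use $K$-points outside $A\times B$.
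\end{question}

\end{document}
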